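\documentclass[11pt,letterpaper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}[thm]{Question}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\db}{\bar\partial}
\newcommand{\gd}{\gamma d}
\newcommand{\ab}{\mathrm{ab}}
\DeclareMathOperator{\dvol}{dvol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\title[Spectral gaps and the $\Gamma$-dimension]{Spectral gaps on linear coverings and the deformation invariance of the $\Gamma$-dimension}
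\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Spectral gap, $L^2$ holomorphic form, Shafarevich map, $\Gamma$-dimension, pluriharmonic map, Busemann function, deformation of K\"ahler manifolds}

\begin{document}

\begin{abstract}
We prove a spectral gap and nonvanishing theorem for coverings of compact K\"ahler manifolds defined by representations with semisimple monodromy, over an arbitrary field.

As applications, we show that the $\Gamma$-dimension is constant in every smooth family of compact K\"ahler manifolds with linear fundamental group, which is the linear case of a conjecture of Campana and Claudon, and that $\chi(X,K_X)>0$ whenever $X$ has a generically large representation with semisimple monodromy.
\end{abstract}

\maketitle

\section{Introduction}

In the early nineties F.~Campana \cite{Cam94} and J.~Koll\'ar \cite{Kol93} constructed a fibration of a compact K\"ahler manifold $X$ which contracts exactly those subvarieties through a very general point whose fundamental group has finite image in $\pi_1(X)$. The dimension $\gd(X)$ of its base is the \emph{$\Gamma$-dimension} of $X$. A representation $\rho$ of $\pi_1(X)$ gives in the same way a number $\gd(X,\rho)$, and $\rho$ is called \emph{generically large} when $\gd(X,\rho)=\dim X$.

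Subvarieties appear and disappear when the complex structure moves. Campana and Claudon have nevertheless conjectured that $\gd(X)$ is invariant under deformation (see \cite{Cla10,DMW24}, and \cite{Kol95} for related problems). This contains the conjecture of de Oliveira, Katzarkov and Ramachandran \cite{DOKR02} that generic largeness is an open condition. Invariance holds for surfaces, by a theorem of Siu, and for certain families of threefolds \cite{Cla10}. In arbitrary dimension Deng, Mese and Wang \cite{DMW24} proved openness for projective families whose central fibre has a generically large complex representation; see the survey \cite{Den25}. Openness bounds the $\Gamma$-dimension of the nearby fibres from below. The opposite bound requires subvarieties of the central fibre to deform, and to our knowledge it has remained open even for linear groups.

We approach the problem through the spectrum of the Laplacian. Gromov \cite{Gro91} obtained a spectral gap, and then $L^2$ holomorphic top forms, from a K\"ahler form having a bounded primitive on the universal cover. Bei, Diverio, Eyssidieux and Trapani \cite{BDET24}, after Eyssidieux \cite{Eys97}, showed that for $(p,0)$-forms the argument survives when this form degenerates. Their key observation is that a form of low energy cannot concentrate over the degeneracy set, because most of its mass lies on translates of a fundamental domain where elliptic estimates control it. We apply this idea to the complex Hessian of a Busemann function composed with a pluriharmonic map.

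Say that $\rho\colon\pi_1(X)\to\GL_m(K)$, where $K$ is any field, has \emph{semisimple monodromy} if the identity component of the Zariski closure of its image, over $\overline K$, is a semisimple group.

\begin{bigthm}[Spectral gap and nonvanishing]\label{A}
Let $X$ be a compact K\"ahler manifold and $\rho$ a representation with semisimple monodromy, with $d=\gd(X,\rho)\ge1$.

Then $0$ is not in the spectrum of the Laplacian $\Delta_{\db,p,0}$ of the universal cover for $0\le p<d$. Moreover, there are a finite \'etale cover $X'\to X$ and a quotient $\tau$ of $\rho|_{\pi_1(X')}$, with $\gd(X',\tau)=d$, such that the covering defined by $\ker\tau$ has a spectral gap in the same degrees and carries a nonzero $L^2$ holomorphic $d$-form.
\end{bigthm}

Two features separate our setting from that of \cite{BDET24}. Our current may be carried by a set of measure zero, so we combine their selection of good translates with unique continuation. It is also not invariant under the deck group, so the twisted index theorem behind the Vafa--Witten trick is unavailable. We replace it by a continuity method in the weight, which works in degree $d<\dim X$ as well.

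Theorem \ref{A} identifies $d$ as the first degree in which $L^2$ holomorphic forms occur. Both the gap and the nonvanishing persist under small deformations, and this leads to our main result.

\begin{bigthm}[Deformation invariance of the $\Gamma$-dimension]\label{B}
Let $\cX\to\D$ be a proper holomorphic submersion onto the disc, whose fibres $X_t$ are connected and K\"ahler. Let $\rho$ be a linear representation of $\pi_1(\cX)=\pi_1(X_t)$ over any field.
\begin{itemize}
\item[(i)] If $\rho$ has semisimple monodromy, then $\gd(X_t,\rho)$ is independent of $t$.
\item[(ii)] If $\rho$ has finite kernel, then $\gd(X_t)$ is independent of $t$.
\end{itemize}
\end{bigthm}

A second application concerns Koll\'ar's questions \cite[18.12]{Kol95} on the sign of $\chi(X,K_X)$. Deng and Wang \cite{DW24b}, following Jost and Zuo \cite{JZ00}, proved that $\chi(X,K_X)\ge0$ if $X$ is projective and has a generically large complex representation. Equality can occur in general type, as Ein and Lazarsfeld \cite{EL97} showed. Strict positivity is known for weakly K\"ahler hyperbolic manifolds \cite{BDET24}.

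\begin{bigthm}[Positivity of the Euler characteristic]\label{C}
Let $X$ be a compact K\"ahler manifold of positive dimension with a generically large representation with semisimple monodromy, over any field.

Then $\chi(X,K_X)>0$, and the universal cover of $X$ carries a nonzero $L^2$ holomorphic top form.
\end{bigthm}

Such manifolds were known to be of general type in characteristic zero \cite{Mok92,Zuo96,CCE15} and, when projective, in positive characteristic \cite{DY24}. Theorem \ref{C} is a holomorphic counterpart of the strict positivity conjectured for perverse sheaves in \cite{DW24a}. We do not treat that conjecture here, nor the deformation problem for non-linear fundamental groups.

\section{Background material and first reductions}

In this section we fix the notation and collect the tools used later. Throughout, $(X,\omega)$ is a connected compact K\"ahler manifold of dimension $n$, with universal cover $X^u$. Coverings are connected and carry the lifted metric. We write $X_\rho=X^u/\ker\rho$, and we abbreviate plurisubharmonic to psh.

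\subsection{The $\Gamma$-reduction}

Let $\rho$ be a homomorphism from $\pi_1(X)$ to any group. An irreducible subvariety of $X$ is \emph{$\rho$-finite} if the irreducible components of its preimage in $X_\rho$ are compact. Equivalently, the fundamental group of a desingularization has finite image under $\rho$.

\begin{thm}[\cite{Cam94}; \cite{Kol93} in the projective case]\label{reduction}
There is an almost holomorphic fibration $X\dashrightarrow S$ with the following property. If $F$ is the (smooth) fibre through a very general point, then the connected components of the preimage of $F$ in $X_\rho$ are compact, and they are maximal among the connected compact analytic subsets of $X_\rho$.
\end{thm}

We call it the \emph{$\rho$-reduction} and put $\gd(X,\rho)=\dim S$. This number does not increase if $\rho$ is replaced by a quotient. It is unchanged by finite \'etale covers and by quotients with finite kernel, and it is zero exactly when $\rho$ has finite image.

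\subsection{Lipschitz weights}

Let $\tilde X\to X$ be a covering, $\psi$ a Lipschitz psh function on $\tilde X$, and $\eta$ a smooth $(p,0)$-form with $p<n$. We consider the positive measure
$$
L_\psi(\eta)=i^{p^2}\eta\wedge\bar\eta\wedge i\partial\db\psi\wedge\frac{\omega^{n-p-1}}{(n-p-1)!}.
$$
If $i\partial\db\psi=(\sum i\beta_l\wedge\bar\beta_l)\,\nu$, with $\nu$ a positive measure and $\beta_l$ measurable $(1,0)$-forms, then $L_\psi(\eta)=\sum|\beta_l\wedge\eta|^2\nu$. In particular, $L_\psi(\eta)=0$ implies $\partial\db\psi\wedge\eta=0$.

Let $\Phi$ be Lipschitz and psh, and let $\|\cdot\|_\Phi$ be the $L^2$ norm with weight $e^{-\Phi}$. For $q=n-p$, the map $\eta\mapsto\hat\eta=\eta\wedge\omega^q/q!$ is a pointwise isometry from $(p,0)$-forms onto $(n,q)$-forms, and
\begin{equation}\label{adjoint}
|\db^*_\Phi\hat\eta|=|\partial\eta-\partial\Phi\wedge\eta|.
\end{equation}
Put $Q_\Phi(\eta)=\|\db\hat\eta\|^2_\Phi+\|\db^*_\Phi\hat\eta\|^2_\Phi$, and call an $L^2$ form $\eta$ \emph{$\Phi$-harmonic} if $Q_\Phi(\eta)=0$. By a \emph{test form} we mean a smooth form with compact support. Test forms are dense in the domain of $Q_\Phi$, since the metric is complete and the weight only contributes bounded terms of order zero. For a test form with $p<n$, the Bochner--Kodaira--Nakano identity \cite[Chapter VII]{Dem12} reads
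\begin{equation}\label{BK}
Q_\Phi(\eta)=\|\db\eta\|_\Phi^2+\int e^{-\Phi}L_\Phi(\eta).
\end{equation}
To pass from smooth to Lipschitz weights, integrate the last term by parts and approximate $\Phi$ locally uniformly by smooth functions whose gradients converge boundedly almost everywhere.

\begin{lem}\label{hormander}
Let $p\ge1$ and let $\eta$ be a $(p,0)$-form in the domain of $Q_\Phi$ with $\db^*_\Phi\hat\eta=0$. Suppose that for some $M<\|\eta\|^2_\Phi$ we have
$|\langle\db\hat\eta,\hat\zeta\rangle_\Phi|^2\le M\,Q_\Phi(\zeta)$
for all test $(p-1,0)$-forms $\zeta$. Then there is a nonzero $\Phi$-harmonic $(p,0)$-form.
\end{lem}

\begin{proof}
H\"ormander's duality argument \cite[Chapter VIII]{Dem12} gives $\alpha$ with $\db\alpha=\db\hat\eta$ and $\|\alpha\|_\Phi^2\le M$. The closed form $\hat\eta-\alpha$ is then not orthogonal to $\hat\eta$. So the projection of $\hat\eta$ on $\ker\db$ is nonzero, and like $\hat\eta$ it is orthogonal to the image of $\db$.
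\end{proof}

A closed set of zero $(2n-1)$-dimensional Hausdorff measure admits, over any compact set, cut-off functions $\vartheta_\varepsilon$ which vanish near it, tend to $1$ almost everywhere, and satisfy $\|d\vartheta_\varepsilon\|_{L^1}\to0$. Such a set is therefore removable for Lipschitz psh functions and for bounded holomorphic functions.

\subsection{$L^2$-Hodge numbers in families}

For a Galois covering with group $\Gamma$, let $h^{p,q}_{(2)}$ be the von Neumann dimension of the space of $L^2$ harmonic $(p,q)$-forms. It vanishes only if this space is zero. Atiyah's theorem \cite{Ati76} gives
\begin{equation}\label{atiyah}
\chi(X,K_X)=\sum_q(-1)^qh^{n,q}_{(2)}=\sum_q(-1)^qh^{n-q,0}_{(2)}.
\end{equation}

\begin{lem}\label{continuity}
Let $\cX\to\D$ be as in Theorem \ref{B}, and fix a Galois covering of $\cX$. The numbers $h^{p,q}_{(2)}(t)$ of the induced coverings of the $X_t$ are continuous in $t$. If $0$ is not in the spectrum of $\Delta_{\db,p,q}$ at $t=0$, then $h^{p,q}_{(2)}(t)=0$ for small $t$.
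\end{lem}

\begin{proof}
We work near $t=0$, where the K\"ahler forms can be chosen to vary smoothly \cite{KS60}. After trivializing the family and the Hermitian bundles involved, the Laplacians $\Delta_t$ are $\Gamma$-invariant elliptic operators on a fixed Hilbert space, with coefficients continuous in $t$. By the elliptic estimate for $\Delta_0$, every $\alpha\in\ker\Delta_t$ satisfies
$$
\|\Delta_0\alpha\|=\|(\Delta_0-\Delta_t)\alpha\|\le o(1)\,(\|\alpha\|+\|\Delta_0\alpha\|).
$$
Given $\varepsilon>0$, the spectral projection $E_\varepsilon$ of $\Delta_0$ for $[0,\varepsilon]$ is thus injective on $\ker\Delta_t$ for small $t$. This proves the second assertion. The von Neumann dimension of the range of $E_\varepsilon$ is finite and decreases to $h^{p,q}_{(2)}(0)$ with $\varepsilon$, so $h^{p,q}_{(2)}$ is upper semicontinuous. Finally $\sum_{p+q=k}h^{p,q}_{(2)}(t)$ is an $L^2$-Betti number, hence constant \cite{Dod77}. Each summand is therefore continuous.
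\end{proof}

\subsection{Discrete systems}

\begin{defn}
A \emph{discrete system} for a group $\Pi$ is a finite family $\tau$ of representations $\tau_i\colon\Pi\to\SL(V_i)$, each over $\C$ or over a non-archimedean local field, such that every subgroup of finite index acts irreducibly on each $V_i$, and the image of $\Pi$ in $\prod\SL(V_i)$ is infinite and discrete.
\end{defn}

\begin{prop}\label{special}
Let $\rho$ have semisimple monodromy and infinite image. Then $\gd(X,\rho)$ is the maximum of $\gd(X',\tau)$, where $X'$ ranges over the finite \'etale covers of $X$ and $\tau$ over the discrete systems for $\pi_1(X')$ which factor through $\rho$.
\end{prop}

\begin{proof}
We only have to attain the value $\gd(X,\rho)$. Put $\Pi=\pi_1(X)$. We may assume that the Zariski closure of $\rho(\Pi)$ is connected. We may also replace $\rho$ by the sum of its composition factors $\rho_a$ over $\overline K$, because a unipotent normal subgroup of a semisimple group is finite. Each $\rho_a$ has determinant one and is irreducible on all subgroups of finite index.

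Let $A\subset\overline K$ be a finitely generated ring containing the matrix entries. There are finitely many subgroups of index at most $m$. By Burnside's theorem, after inverting one element of $A$, each of them spans the full matrix algebra over $A$ in each $\rho_a$. There are countably many homomorphisms $s$ from $A$ to global fields, and each gives a representation $\rho_s=\bigoplus\rho_{a,s}$ which factors through $\rho$.

Each $\rho_{a,s}$ has semisimple monodromy. Indeed, it is absolutely irreducible, so the identity component of its Zariski closure is reductive. A weight space of the central torus is stable under a subgroup of index at most $m$, hence is the whole space. The torus therefore consists of scalars of determinant one and is trivial.

Next, if $\rho(\gamma)$ has infinite order, then so has some $\rho_s(\gamma)$. Suppose first that an eigenvalue $\alpha$ is not a root of unity. In characteristic $\ell>0$, reduce $A[\alpha]\otimes_{\mathbb F_\ell[\alpha]}\mathbb F_\ell(\alpha)$ modulo a maximal ideal. In characteristic zero reduce $A[\alpha]\otimes\Q$, sending $\alpha$ to a large integer if it is transcendental. If instead all eigenvalues are roots of unity, then the characteristic is zero and some $\rho(\gamma^e)\ne1$ is unipotent. It then suffices to keep one entry of $\rho(\gamma^e)-1$ nonzero.

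Choose a finite sum $\rho'$ of representations $\rho_s$ with $\gd(X,\rho')$ maximal. By maximality, the fibre $F$ of the $\rho'$-reduction through a very general point is $\rho_s$-finite for every $s$. Hence $\rho(\pi_1(F))$ is a finitely generated linear torsion group, so it is finite. Thus $\gd(X,\rho')=\gd(X,\rho)$.

Finally, pass to a subgroup of finite index on which the summands of $\rho'$ have connected Zariski closure, and replace them by their absolutely irreducible composition factors. Each takes values in some $\SL_k(\mathcal O_S)$, where $\mathcal O_S$ is a ring of $S$-integers in a global field and $S$ includes the archimedean places. This group is discrete in the product of the groups $\SL_k$ over the completions at $S$. Complexifying at the real places, we obtain $\tau$.
\end{proof}

\subsection{Pluriharmonic maps}\label{harmonic}

Let $\tau$ be a discrete system for $\pi_1(X)$. Let $Y_i$ be the space of norms on $V_i$ which induce a fixed norm on $\det V_i$. In the complex case we take Hermitian norms, and $Y_i$ is a symmetric space. Otherwise we take ultrametric norms, and $Y_i$ is the Bruhat--Tits building of $\SL(V_i)$.

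By irreducibility, $\pi_1(X)$ fixes no point at infinity of $Y_i$. Hence there is an equivariant Lipschitz pluriharmonic map $u_i\colon X^u\to Y_i$ \cite{Cor88,GS92,KS97}. The map $u=(u_i)$ descends to $X_\tau$, where it is proper by discreteness. For $v\ne0$ in $V_i$ or in an exterior power, put $g_v(x)=\log\|v\|_{u_i(x)}$. This is a Lipschitz function.

\emph{The complex case} \cite{Cor88,Sim92}. The map $u_i$ is real analytic. The flat connection is $\nabla+\theta_i+\theta_i^*$, where $\nabla$ is unitary and $\theta_i$ is a traceless Higgs field with $d^\nabla\theta_i=0$. Up to a constant, $du_i=\theta_i+\theta_i^*$. If $\xi$ is a $(1,0)$-vector and $B=\theta_i(\xi)$, differentiating $|v|^2$ twice gives
\begin{equation}\label{levi}
\partial\db g_v(\xi,\bar\xi)=\frac{|(Bv)^\perp|^2+|(B^*v)^\perp|^2}{|v|^2},
\end{equation}
where $\perp$ denotes the component orthogonal to $v$. Let $\cN_i\subset\Omega^1_X$ be the annihilator of $\ker\theta_i$.

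\emph{The non-archimedean case} \cite{GS92,Eys04}. The apartment of a basis $(e_j)$ consists of the norms $\|\sum a_je_j\|=\max|a_j|e^{y_j}$. Off a closed set of Hausdorff codimension at least two, $u_i$ maps locally into an apartment and the functions $y_j\circ u_i=g_{e_j}$ are pluriharmonic. The forms $\lambda_j=\partial(y_j\circ u_i)$ are well defined up to order, and their symmetric functions extend holomorphically to $X$. Over a Zariski open set $X^\circ$ they are therefore the sheets of a finite unramified covering $\Sigma_i\subset T^*X^\circ$, possibly disconnected. The sheets are bounded closed holomorphic forms. Let $\cN_i$ be their span.

In both cases, a Lipschitz convex function of $u_i$ is psh. The sum $\cN=\sum\cN_i$ is a holomorphic subbundle of $\Omega^1_X$ over an open set of full measure. Its rank is positive since $u$ is not constant. Any Lipschitz function $g$ of $u$ satisfies $\partial g\in\cN$ almost everywhere.

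\subsection{Fundamental groups of fibres}

The next consequence of Deligne's theory is needed only for Theorem \ref{B}(ii).

\begin{lem}\label{fibres}
Let $W$ be a general fibre of an almost holomorphic fibration of $X$, and let $M$ be the image of $\pi_1(W)$ in $\Pi=\pi_1(X)$. Then $M$ is normal, and for $V=M^{\ab}\otimes\C$ the following hold.
\begin{itemize}
\item[(i)] The representation of $\Pi$ on $V$ has semisimple monodromy.
\item[(ii)] The natural map $M\to V$ extends to a $1$-cocycle $\Pi\to V$.
\item[(iii)] $H^1(M,\Q)$ is a sub-Hodge structure of $H^1(W,\Q)$.
\end{itemize}
\end{lem}

\begin{proof}
After modifications we have a holomorphic map $f\colon X\to S$, smooth over a Zariski open set $S^*$, such that $X^*=f^{-1}(S^*)$ is the complement of a simple normal crossing divisor. As $\pi_1(X^*)\to\Pi$ is onto, $M$ is normal. The local system $V|_{X^*}$ comes from a quotient of the local system $H_1(W,\C)$ on $S^*$.

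The latter underlies a variation of Hodge structure, polarized by the K\"ahler class. So it is semisimple, its isotypic components are subvariations, and each simple summand underlies a polarized complex variation \cite[\S7]{Sch73}, \cite[\S1]{Del87}. On any finite cover of $S^*$, the determinant of a simple summand is a unitary character with values in the algebraic integers, and so are its Galois conjugates. It has finite order by Kronecker's theorem. This proves (i), as in \cite[4.2.9]{Del71}.

Since $V$ is a local system on all of $X$, the variation on $V|_{X^*}$ extends to $X$ \cite[4.11]{Sch73}. The global invariant cycle theorem then says that
$$
H^1(X,V)\longrightarrow H^1(W,V)^{\pi_1(S^*)}
$$
is onto. Let us recall why. Integration along the fibres against $\omega^{\dim W}$ shows that $H^2(S^*,V)\to H^2(X^*,V)$ is injective, so an invariant class lifts to $H^1(X^*,V)$. By the Hodge theory of variations on compact K\"ahler manifolds \cite[\S2]{Zuc79}, the construction of \cite[3.2]{Del71} applies to $V\oplus\overline V$. It gives a mixed Hodge structure on $H^1(X^*,V\oplus\overline V)$ whose lowest weight part comes from $X$. Restriction to $W$ is a morphism to a pure structure of that weight, and strictness concludes.

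Thus every equivariant map $H_1(W,\C)\to V$ is the restriction of a cocycle on $\Pi$. This gives (ii). It also shows that every such map factors through $M$. Hence the kernel of the natural map $H_1(W,\C)\to V$ has no simple summand in common with $V$. It is then a sum of isotypic components, which proves (iii).
\end{proof}

\section{Spectral Gap and Nonvanishing for Busemann Weights}

We first prove a gap and a nonvanishing theorem for an abstract weight. We then construct the weight from a discrete system and deduce Theorem \ref{A}.

\subsection{Spectral gap}

In this subsection and the next, $\tilde X\to X$ is a Galois covering with group $\Gamma$, and $\cN\subset\Omega^1_X$ is any holomorphic subbundle of rank $r\ge1$ over an open set of full measure. We write $\cN\wedge\eta=0$ if $\beta\wedge\eta=0$ for all $\beta\in\cN$. For a form of degree less than $r$ this forces $\eta=0$.

\begin{defn}
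A Lipschitz psh function $\varphi$ on $\tilde X$ is \emph{positive along $\cN$} if the following holds. Whenever $\psi$ is a locally uniform limit of functions $\varphi\circ\gamma_j+c_j$, with $\gamma_j\in\Gamma$ and $c_j\in\R$, and $\eta$ is a holomorphic $p$-form on $\tilde X$ with $p<n$ and $L_\psi(\eta)=0$, we have $\cN\wedge\eta=0$.
\end{defn}

\begin{thm}\label{gap}
Let $\varphi$ be positive along $\cN$, and let $\Phi$ be a Lipschitz function with $\Phi-\varphi$ psh. Then there is $c>0$ such that
$$
Q_{t\Phi}(\eta)\ge c\,\|\eta\|^2_{t\Phi}
$$
for all $t\in[0,1]$ and all test $(p,0)$-forms $\eta$ with $p<r$. In particular, $0$ is not in the spectrum of $\Delta_{\db,p,0}$ on $\tilde X$ for $p<r$.
\end{thm}

The proof needs two preliminary statements.

\begin{lem}\label{limit}
Let $\psi_j\to\psi$ locally uniformly, where the $\psi_j$ are psh and uniformly Lipschitz. Let $\eta_j$ be smooth $(p,0)$-forms, $p<n$, bounded in $L^2_{\rm loc}$. Suppose that the measures $|\db\eta_j|^2\dvol+L_{\psi_j}(\eta_j)$ tend to zero on compact sets. Then a subsequence converges in $L^2_{\rm loc}$ to a holomorphic form $\eta$ with $L_\psi(\eta)=0$.
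\end{lem}

\begin{proof}
The operator $\db$ has injective symbol on $(p,0)$-forms. By the elliptic estimate and Rellich's lemma, a subsequence converges in $L^2_{\rm loc}$ to a holomorphic form $\eta$. The same estimate for $\eta_j-\eta$ gives convergence in $W^{1,2}_{\rm loc}$. If $\chi$ is a test function, Stokes' formula expresses $\int\chi L_{\psi_j}(\eta_j)$ as a constant times
$$
\int\db\psi_j\wedge d(\chi\,\eta_j\wedge\bar\eta_j)\wedge\omega^{n-p-1}.
$$
The first factor converges weakly-$*$ in $L^\infty$ and the second strongly in $L^1$. Hence $\int\chi L_\psi(\eta)=0$.
\end{proof}

The second is our version of the non-concentration principle of \cite[\S3.1]{BDET24}.

\begin{prop}\label{nonconc}
Let $\varphi$ be positive along $\cN$ and let $\Psi$ be Lipschitz. There is $c>0$ such that all test $(p,0)$-forms with $p<r$ satisfy
$$
\|\db\eta\|^2_\Psi+\int e^{-\Psi}L_\varphi(\eta)\ge c\,\|\eta\|^2_\Psi.
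$$
\end{prop}

\begin{proof}
Otherwise there are test forms $\eta_j$ of one degree $p<r$ and positive numbers $\varepsilon_j\to0$ such that the measures
$$
\mu_j=e^{-\Psi}|\eta_j|^2\dvol,\qquad\nu_j=e^{-\Psi}\bigl(|\db\eta_j|^2\dvol+L_\varphi(\eta_j)\bigr)
$$
have mass $1$ and at most $\varepsilon_j$, respectively. Fix a point $o$ and a relatively compact measurable fundamental domain $D$. Since $\tilde X$ has at most exponential growth, for large $A$ the function $w=e^{-A\dist(o,\cdot)}$ satisfies $\sum_\gamma w\circ\gamma^{-1}\le C$. Therefore
$$
\sum_{\gamma\in\Gamma}\int w\circ\gamma^{-1}\,d(\mu_j+\varepsilon_j^{-1}\nu_j)\le2C=2C\sum_{\gamma\in\Gamma}\mu_j(\gamma D).
$$
So there is $\gamma_j\in\Gamma$ with
$$
0<\int w\circ\gamma_j^{-1}\,d(\mu_j+\varepsilon_j^{-1}\nu_j)\le2C\,\mu_j(\gamma_jD).
$$
Let $\eta_j'$ be the multiple of $\gamma_j^*\eta_j$ with unweighted norm $1$ on $D$. Put $\psi_j=\varphi\circ\gamma_j-\varphi(\gamma_jo)$; by Ascoli's theorem we may assume $\psi_j\to\psi$. The functions $\Psi\circ\gamma_j-\Psi(\gamma_jo)$ are locally uniformly bounded, so the last inequality shows that Lemma \ref{limit} applies to $\eta_j'$ and $\psi_j$. We obtain a nonzero holomorphic $p$-form $\eta$ with $L_\psi(\eta)=0$. Then $\cN\wedge\eta=0$, which is impossible for $p<r$.
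\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
For each $t\ge0$ there is $C_t$ such that all test $(p,0)$-forms with $p<n$ satisfy
\begin{equation}\label{energy}
\|\db\eta\|^2_{t\Phi}+\int e^{-t\Phi}L_\varphi(\eta)\le C_t\bigl(Q_{t\Phi}(\eta)+\|\eta\|_{t\Phi}\,Q_{t\Phi}(\eta)^{1/2}\bigr).
\end{equation}
For $t>0$ this follows from \eqref{BK}, as $L_{t\Phi}\ge tL_\varphi$. For $t=0$ it is Gromov's argument: $i\partial\db\varphi$ has a bounded primitive, so $\int L_\varphi(\eta)\le C\|\eta\|\,\|d\eta\|$, while $\|\partial\eta\|^2\le Q_0(\eta)=\|\db\eta\|^2$.

By \eqref{energy} and Proposition \ref{nonconc}, for $p<r$ the number $c(t)=\inf Q_{t\Phi}(\eta)^{1/2}/\|\eta\|_{t\Phi}$ is positive for every $t$. Now put $\eta'=e^{(t'-t)\Phi/2}\eta$. Since $\Phi$ is Lipschitz,
\begin{equation}\label{gauge}
\|\eta'\|_{t'\Phi}=\|\eta\|_{t\Phi},\qquad Q_{t'\Phi}(\eta')^{1/2}\le Q_{t\Phi}(\eta)^{1/2}+C|t-t'|\,\|\eta\|_{t\Phi}.
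\end{equation}
Hence $c(t)$ is continuous, and it has a positive minimum on $[0,1]$.
\end{proof}

\subsection{Nonvanishing}

\begin{thm}\label{nonvanishing}
Let $\varphi$ be positive along $\cN$, and let $h\ge0$ be a Lipschitz psh exhaustion of $\tilde X$ vanishing at a point $x_0$. Assume that $\partial\varphi,\partial h\in\cN$ almost everywhere. Assume also that, for some $\delta>0$, the component $U$ of $\{h<4\delta\}$ containing $x_0$ carries a closed holomorphic $r$-form $\eta_0\ne0$ with $\cN\wedge\eta_0=0$.

Then $\tilde X$ carries a closed $L^2$ holomorphic $r$-form $\eta\ne0$ with $\cN\wedge\eta=0$.
\end{thm}

\begin{proof}
Put $\kappa(x)=\sqrt{1+x^2}$ and $\Phi=\varphi+s\,\kappa(h)$, with $s\ge1$. We first find a $\Phi$-harmonic form for large $s$, and then we remove the weight.

Let $\chi$ be a smooth function equal to $1$ on $[0,2\delta]$ and to $0$ on $[3\delta,\infty)$. Extend $\eta=\chi(h)\eta_0$ by zero outside $U$. Since $\partial h\wedge\eta_0=\partial\Phi\wedge\eta_0=0$, formula \eqref{adjoint} gives $\db^*_\Phi\hat\eta=0$. The form $\db\hat\eta$ is supported in the compact set $E=U\cap\{2\delta\le h\le3\delta\}$. For a test $(r-1,0)$-form $\zeta$, the pointwise product of $\db\hat\eta$ and $\hat\zeta$ has modulus $|\db\hat\eta\wedge\bar\zeta|\le C|\partial h\wedge\zeta|$. As $i\partial\db\Phi\ge\kappa''(h)\,i\partial h\wedge\db h$, the Cauchy--Schwarz inequality and \eqref{BK} yield
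$$
|\langle\db\hat\eta,\hat\zeta\rangle_\Phi|^2\le C'\Bigl(\int_Ee^{-\Phi}\dvol\Bigr)\int e^{-\Phi}L_\Phi(\zeta)\le C''e^{-s\kappa(2\delta)}\,Q_\Phi(\zeta).
$$
On the other hand $\|\eta\|_\Phi^2\ge c'e^{-s\kappa(\delta)}$. All the constants are positive and independent of $s$. We fix $s$ large, and Lemma \ref{hormander} gives a nonzero $\Phi$-harmonic $(r,0)$-form.

Next, let $\eta$ be any $t\Phi$-harmonic $(r,0)$-form, $0\le t\le1$. We claim that it is holomorphic and closed, with $\cN\wedge\eta=0$. This is clear if $r=n$. If $r<n$, approximate $\eta$ by test forms $\eta_j$ with $Q_{t\Phi}(\eta_j)\to0$. By \eqref{energy} and Lemma \ref{limit}, $\eta$ is holomorphic and $L_\varphi(\eta)=0$. Hence $\cN\wedge\eta=0$, and \eqref{adjoint} gives $\partial\eta=t\,\partial\Phi\wedge\eta=0$.

Suppose that such an $\eta$ is nonzero, and put $\eta'=e^{(t'-t)\Phi/2}\eta$ with $t'\in[0,1]$. By the claim, $\db^*_{t'\Phi}\hat\eta'=0$. By \eqref{gauge} and Theorem \ref{gap} in degree $r-1$,
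$$
|\langle\db\hat\eta',\hat\zeta\rangle_{t'\Phi}|^2\le c^{-1}C^2|t-t'|^2\,\|\eta'\|^2_{t'\Phi}\,Q_{t'\Phi}(\zeta).
$$
So Lemma \ref{hormander} gives a nonzero $t'\Phi$-harmonic form whenever $C|t-t'|<\sqrt c$. Starting from $t=1$, we reach $t=0$ in finitely many steps.
\end{proof}

\subsection{Busemann weights}

We return to a discrete system $\tau$ and to the notation of Subsection \ref{harmonic}. For each non-archimedean index choose $v_i\in V_i\setminus\{0\}$ and put $\varphi_i=g_{v_i}$. For each complex index choose a basis $(e_j)$ and put $\varphi_i=\sum_kg_{e_1\wedge\dots\wedge e_k}$. We call $\varphi=\sum\varphi_i$ a \emph{Busemann weight}.

\begin{prop}\label{busemann}
Every Busemann weight is positive along $\cN$, both on $X^u$ and on $X_\tau$.
\end{prop}

We need two lemmas. The first is a variant of an argument of Mok \cite{Mok92}.

\begin{lem}\label{normal}
Let $i$ be a complex index. On an open set of full measure, $\theta_i(\xi)$ is a normal endomorphism only if it is zero. On this set $\ker du_i=\ker\theta_i$, and this is also the kernel of the Levi form of $\varphi_i$.
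\end{lem}

\begin{proof}
We drop the index. Off a proper analytic subset, the Higgs bundle splits holomorphically on small balls into the joint generalized eigenspaces of the commuting endomorphisms $\theta(\xi)$. If $\theta(\xi)\ne0$ is normal, it has two distinct eigenvalues, being traceless. So one of the finitely many projections $P\ne0,1$ onto sums of joint eigenspaces is self-adjoint at that point. This is a real analytic condition, and it suffices to show that it cannot hold on a whole ball.

Suppose it does. Then $P$ is holomorphic, self-adjoint and commutes with $\theta$, so it is flat. We regard it as an element of $\operatorname{End}V$. Let $\mathcal A$ be the algebra of those $B\in\operatorname{End}V$ whose adjoint for the norm $u(x)$ is independent of $x\in X^u$. It is normalized by $\pi_1(X)$, and it contains $P$ by real analyticity. For $B\in\mathcal A$, the flatness of $B$ and $B^*$ gives $\nabla B\pm[\theta+\theta^*,B]=0$. Thus $B$ commutes with $\theta$, hence with $P$. So $P$ is one of the finitely many central idempotents of $\mathcal A$, and a subgroup of finite index commutes with it. This contradicts irreducibility.

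If $du$ kills a real vector with $(1,0)$-part $\xi$, then $\theta(\xi)$ is skew-adjoint, hence normal. If the Levi form vanishes on $\xi$, then by \eqref{levi} both $\theta(\xi)$ and its adjoint preserve a complete flag, so again $\theta(\xi)$ is normal.
\end{proof}

\begin{lem}\label{stokes}
Let $T$ be a bounded, smooth, closed, semipositive $(1,1)$-form on a Zariski open subset of $X$, of rank $k$ almost everywhere. Write pointwise $T=\sum i\beta_l\wedge\bar\beta_l$, and let $\cN'$ be the span of the $\beta_l$. Suppose that a covering $\tilde X$ has a Lipschitz exhaustion $H$ with $\partial H-\mu\in\cN'$ almost everywhere, where $\mu$ is a holomorphic $1$-form on $X$.

Then every Lipschitz psh function $g$ on $\tilde X$ satisfies $\partial g\in\cN'$ almost everywhere.
\end{lem}

\begin{proof}
We may assume $k<n$. Put $\Theta=T^k\wedge\omega^{n-k-1}$. Almost everywhere, a $(1,0)$-form $\beta$ satisfies $\beta\wedge\Theta=0$ if $\beta\in\cN'$, and $i\beta\wedge\bar\beta\wedge\Theta>0$ otherwise. Let $\chi=\max(b-H,0)$ with $b\in\R$, and let $\vartheta_\varepsilon$ cut off the set where $T$ is undefined. Applying Stokes' formula to $\vartheta_\varepsilon\chi\,\bar\mu\wedge\Theta$ and letting $\varepsilon\to0$, we get
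$$
0=\int_{H<b}i\partial H\wedge\bar\mu\wedge\Theta=\int_{H<b}i\mu\wedge\bar\mu\wedge\Theta.
$$
As $b$ is arbitrary, $\mu\in\cN'$, and so $\partial\chi\wedge\Theta=0$. Consequently
$$
\int\vartheta_\varepsilon\chi\,e^g\,i\partial g\wedge\db g\wedge\Theta\le\int\vartheta_\varepsilon\chi\,i\partial\db e^g\wedge\Theta=-\int\chi\,i\partial\vartheta_\varepsilon\wedge\db e^g\wedge\Theta,
$$
and the last term tends to zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{busemann}]
Up to a constant, $\varphi$ depends only on the chosen lines and flags. These range over compact spaces on which $\pi_1(X)$ acts. So limits of translates of $\varphi$ are again Busemann weights, up to constants. It is therefore enough to show that a holomorphic form $\eta$ on $X^u$ with $L_\varphi(\eta)=0$ satisfies $\cN\wedge\eta=0$.

We have $L_{\varphi_i}(\eta)=0$ for all $i$. For a complex index, Lemma \ref{normal} gives $\cN_i\wedge\eta=0$.

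Let $i$ be non-archimedean. Pull $\Sigma_i$ back to the preimage of $X^\circ$ in $X^u$. This preimage is connected, so the pull-back has finitely many components. For $v\ne0$, the function $g_v$ is, locally on the regular set of $u_i$, a maximum of functions $y_j\circ u_i+\text{const}$. Hence $\partial g_v$ is almost everywhere one of the sheets. Let $\Sigma(v)$ be the union of the components in which it lies over a set of positive measure. Since $\partial\db\varphi_i\wedge\eta=0$, the form $\partial\varphi_i\wedge\eta$ is holomorphic on $X^u$. By the identity principle, $\lambda\wedge\eta=\partial\varphi_i\wedge\eta$ for every sheet $\lambda$ of $\Sigma(v_i)$. Thus
\begin{equation}\label{difference}
(\lambda-\lambda')\wedge\eta=0\quad\text{for all sheets $\lambda,\lambda'$ of $\Sigma(v_i)$.}
\end{equation}

It remains to see that these differences, together with the complex $\cN_i$, span $\cN$. Let $X'\to X$ be a finite \'etale cover whose fundamental group $\Pi'$ preserves every component, for all $i$. On a Zariski open subset of $X'$ consider the bounded closed form
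$$
T=\sqrt{-1}\sum_{i\ \rm complex}\operatorname{tr}(\theta_i\wedge\theta_i^*)+\sqrt{-1}\sum_{i\ \rm non\text{-}arch.}\ \sum_{\lambda,\lambda'\in\Sigma(v_i)}(\lambda-\lambda')\wedge\overline{(\lambda-\lambda')}.
$$
The associated space $\cN'$ satisfies $\cN'\wedge\eta=0$, by \eqref{difference} and the complex case.

Choose a basis of each $V_i$. In the non-archimedean case take it inside the orbit $\Pi'v_i$, which is possible by irreducibility. Let $H_i$ be the maximum of the $g_v$ over this basis. The corresponding function on $Y_i$ is proper and bounded below, because the norm on $\det V_i$ is fixed. So $H=\sum H_i$ is a Lipschitz exhaustion of $X'_\tau$.

For a complex index, $\partial H_i\in\cN_i\subset\cN'$. For a non-archimedean one, $\Sigma(\gamma v_i)=\gamma\Sigma(v_i)=\Sigma(v_i)$ for $\gamma\in\Pi'$, so $\partial H_i$ is almost everywhere a sheet of $\Sigma(v_i)$. The average $\mu_i$ of these sheets is bounded, hence extends to a holomorphic form on $X'$, and $\partial H_i-\mu_i\in\cN'$. Lemma \ref{stokes} now applies with $\mu=\sum\mu_i$. Every sheet $\lambda_j$ of $\Sigma_i$ is locally of the form $\partial g_{e_j}$, so it lies in $\cN'$ almost everywhere. Hence $\cN'=\cN$.
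\end{proof}

\subsection{The first nonvanishing degree}

\begin{thm}\label{main}
Let $\tau$ be a discrete system for $\pi_1(X)$ and let $d=\gd(X,\tau)$. Then $0$ is not in the spectrum of $\Delta_{\db,p,0}$ for $p<d$, either on $X_\tau$ or on $X^u$. Moreover $X_\tau$ carries a nonzero $L^2$ holomorphic $d$-form.
\end{thm}

Together with Proposition \ref{special}, this proves Theorem \ref{A}.

\begin{proof}
Let $r$ be the rank of $\cN$. We prove the statement with $r$ in place of $d$, and then show that $r=d$. The gap follows from Theorem \ref{gap} and Proposition \ref{busemann}.

To apply Theorem \ref{nonvanishing} on $X_\tau$ we need $h$ and $\eta_0$. Write $u=(u_\infty,u_f)$, separating the complex factors from the others. Among the open cells of the product building met by $u_f$, choose one of maximal dimension. Points near this cell lie in it or in cells of larger dimension, so its preimage $O$ is open. On $O$, the coordinates of a fixed apartment give closed holomorphic forms $\lambda_j$ which span the non-archimedean $\cN_i$.

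Choose $x_0\in O$ in the open sets of Lemma \ref{normal}, at which $\cN$ and the sum $\cN_\infty$ of the complex $\cN_i$ have their generic ranks. Near $x_0$ the map $u_\infty$ has constant rank, and its fibres form a holomorphic foliation with conormal bundle $\cN_\infty$. Take holomorphic first integrals $z_l$ whose differentials span $\cN_\infty$. By the constant rank theorem, $z_l=G_l\circ u_\infty$ with $G_l$ real analytic near $u_\infty(x_0)$.

Put $h=\sum\dist(u_i,u_i(x_0))$. For small $\delta$, the set $U$ of Theorem \ref{nonvanishing} lies in $O$, and the functions $G_l\circ u_\infty$ are defined on $U$. They are real analytic, and holomorphic near $x_0$, hence holomorphic on $U$. Let $\eta_0$ be a product of $r$ forms among the $\lambda_j$ and the $d(G_l\circ u_\infty)$ which are independent at $x_0$. They all lie in $\cN$, so $\cN\wedge\eta_0=0$. We thus obtain a closed $L^2$ holomorphic $r$-form $\eta\ne0$ on $X_\tau$ with $\cN\wedge\eta=0$.

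The psh functions $\dist(u_i,y)$ are constant on connected compact analytic subsets of $X_\tau$, so $u$ is constant on them too. Hence $\cN$ annihilates the tangent spaces to the fibres of the $\tau$-reduction, and $r\le d$.

For the converse we use Poincar\'e series, as in \cite{Gro91} and \cite[Chapter 13]{Kol95}. By the mean value inequality, $\sum_\gamma|\gamma^*\eta|^2$ converges locally uniformly. So $P_k=\sum_\gamma(\gamma^*\eta)^{\otimes k}$ is a holomorphic section of $(\Omega_X^r)^{\otimes k}$ for $k\ge2$. Take a very general point $x$ at which $\cN$ is defined, with a lift $\tilde x$ at which $\eta\ne0$. Near $\tilde x$ the form $\eta$ generates $\Lambda^r\cN$ and defines a foliation of codimension $r$. We have $\gamma^*\eta=f_\gamma\eta$, and the $f_\gamma$ are constant on the leaves because all these forms are closed.

Put $p_k=\sum f_\gamma^k$. At each point, the meromorphic function
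$$
z\longmapsto\sum_\gamma\frac{f_\gamma^2}{1-zf_\gamma}
$$
has Taylor coefficients $p_2,p_3,\dots$, and its poles are the inverses of the nonzero $f_\gamma$. So the power sums determine the countable set of nonzero values $f_\gamma$. As $f_1=1$, we have $p_l(\tilde x)\ne0$ for some $l\ge2$. For suitable constants $c_k$, the germ of the leaf through $x$ lies in the analytic set
$$
\{P_k^{\otimes l}=c_kP_l^{\otimes k}\ \text{ for all }k\ge2\}\subset X.
$$
Let $W$ be an irreducible component containing this germ, and let $\tilde W\ni\tilde x$ be an irreducible component of its preimage. Choose a branch $b=p_l^{-1/l}$. On $\tilde W$ near $\tilde x$ we have $(b^kp_k)^l=c_k$, so the power sums of the $bf_\gamma$ are constant. Hence $b=bf_1$ takes countably many values there, and is constant. It follows that $P_l=c\,\eta^{\otimes l}$ on all of $\tilde W$, with $c\ne0$. Thus $|\eta|$ is a nonzero constant on a general fibre of $\tilde W\to W$, and this fibre is finite by square summability. So $W$ is $\tau$-finite, and $n-d\ge\dim W\ge n-r$.
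\end{proof}

\begin{rem}
In characteristic zero, the equality $r=d$ is in substance contained in the factorization theorems of Mok \cite{Mok92} and Zuo \cite{Zuo96}. Here it follows from the existence of $\eta$, in any characteristic.
\end{rem}

\section{Geometric Consequences}

We now prove Theorem \ref{B}, first for semisimple monodromy and then in the presence of a solvable radical. We end with the Euler characteristic.

\subsection{Deformations with semisimple monodromy}

\begin{proof}[Proof of Theorem \ref{B}(i)]
We may assume that $\rho$ has infinite image. The set of finite covers and discrete systems in Proposition \ref{special} depends only on the group and on $\rho$. It is therefore enough to show that $d(t)=\gd(X_t,\tau)$ is locally constant when $\tau$ is a discrete system. We work near $t=0$.

By Theorem \ref{main}, $d(t)$ is the least $p$ such that $h^{p,0}_{(2)}(t)>0$ for the covering defined by $\tau$. For $p<d(0)$ there is a spectral gap at $t=0$, so $h^{p,0}_{(2)}(t)=0$ for small $t$ by Lemma \ref{continuity}. For $p=d(0)$ we have $h^{p,0}_{(2)}(0)>0$, so $h^{p,0}_{(2)}(t)>0$ for small $t$ by the same lemma. Hence $d(t)=d(0)$.
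\end{proof}

\begin{rem}
Some hypothesis on $\rho$ is necessary. If $X_0$ is a product of two elliptic curves and $\rho$ is the projection onto the fundamental group of one factor, then $\gd(X_0,\rho)=1$. For a simple torus $X_t$ near $X_0$ we have $\gd(X_t,\rho)=2$.
\end{rem}

\subsection{Linear fundamental groups}

Suppose that $\rho\colon\Pi=\pi_1(X)\to\GL_m(K)$ has finite kernel. After a finite \'etale cover, the Zariski closure $G$ of $\rho(\Pi)$ is connected. In characteristic zero we may also assume that $K=\C$ and that $\rho(\Pi)$ is \emph{neat}: the eigenvalues of each element generate a torsion-free group \cite[Theorem 6.11]{Rag72}. Let $\sigma$ be the induced homomorphism from $\Pi$ to the quotient of $G$ by its radical. It has semisimple monodromy.

As in \cite{CCE15}, the radical is studied on the fibres of the $\sigma$-reduction. We measure its contribution by a cup length, following Catanese's description of the Albanese dimension \cite{Cat91}. Let $F$ be a connected compact oriented manifold with a homomorphism $\pi_1(F)\to\Pi$, whose image is $R$. Let $a(F)$ be the largest $k$ such that, for some subgroup $R'\subset R$ of finite index, some $k$ classes in $H^1(R',\R)$ have nonzero product on the corresponding finite cover of $F$.

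A map $F_1\to F$ of nonzero degree has image of finite index on fundamental groups, and its lifts to finite covers are injective on real cohomology. Hence
\begin{equation}\label{degree}
a(F_1)=a(F).
\end{equation}

\begin{prop}\label{formula}
If $F$ is the fibre of the $\sigma$-reduction through a very general point, then
$$
\gd(X)=\gd(X,\sigma)+\tfrac12\,a(F).
$$
\end{prop}

\begin{proof}
The image $R$ of $\pi_1(F)$ is normal in $\Pi$. The finite group $\sigma(R)$ is normalized by a Zariski dense subgroup of a connected group, so it is central. Therefore $\rho(R)$ lies in a Borel subgroup of $G$, and $\rho([R,R])$ is unipotent.

Let $W$ be the fibre, through a very general point of $X$ lying on $F$, of the reduction associated with $\Pi\to\Pi/[R,R]$. Let $M$ be the image of $\pi_1(W)$ in $\Pi$. Since $\sigma$ kills $[R,R]$, we have $W\subset F$ and $M\subset R$. The image of $M$ in $R^{\ab}$ is finite, so $\rho(M)$ is finitely generated and virtually unipotent.

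We claim that $M$ is finite. In positive characteristic, finitely generated unipotent groups are finite, and we are done. In characteristic zero, $\rho(M)$ is unipotent by neatness. Suppose that it is nontrivial. The $\Q$-span $\mathfrak m\subset\mathfrak{gl}_m(\C)$ of its logarithms is its Malcev Lie algebra, and $M^{\ab}\otimes\Q=\mathfrak m/[\mathfrak m,\mathfrak m]\ne0$. By Lemma \ref{fibres}(i), the solvable normal subgroup $\rho(R)$ acts on this space through a finite group. If some $\gamma\in R$ acted nontrivially, a cyclotomic polynomial other than $x-1$, evaluated at $\operatorname{Ad}\rho(\gamma)$, would have a kernel in $\mathfrak m$. A ratio of two eigenvalues of $\rho(\gamma)$ would then be a nontrivial root of unity, against neatness. So $R$ acts trivially. The cocycle of Lemma \ref{fibres}(ii) therefore restricts to a homomorphism $R\to M^{\ab}\otimes\C$ which is nonzero on $M$. This is impossible, as $M$ has finite image in $R^{\ab}$. The claim follows, and it gives $\gd(X)=n-\dim W$.

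Put $e=\dim F-\dim W$; we must show that $a(F)=2e$. By Lemma \ref{fibres}(iii), the Albanese torus of $F$ has a quotient $A$ with $H^1(A,\Q)=H^1(R,\Q)$. A subvariety of $F$ is contracted by $F\to A$ exactly when the fundamental group of its desingularization has finite image in $R^{\ab}$. So the $W$ are components of general fibres of this map, and the image of $F$ has dimension $e$. Suitable $e$ holomorphic $1$-forms on $A$ and their conjugates then have a nonzero product in $H^{2e}(F,\C)$. Thus $a(F)\ge2e$.

Conversely, a class in $H^1(R',\R)$ is represented on the finite cover of $F$ by the real part of a holomorphic $1$-form. On the preimage of each $W$ this real part is exact, since $M$ is finite, and hence it is zero. The $W$ pass through a dense subset of $F$ and have real codimension $2e$. So any product of more than $2e$ such forms vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}(ii)]
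We replace $\cX$ by a finite \'etale cover as above. The statement is local, so we may assume that the fibres carry K\"ahler forms $\omega_t$ depending smoothly on $t$. By part (i), the fibres of the $\sigma$-reductions have a dimension $k$ independent of $t$. If $k=0$, then $\gd(X_t)=n$ for all $t$. So let $k>0$.

We first place these fibres in one family, by the argument of \cite{Cam94}. Let $\cX_\sigma$ be the covering of $\cX$ defined by $\ker\sigma$. The Barlet space of its compact $k$-cycles \cite{Bar75} has countably many irreducible components. For every $t$, almost every point over $X_t$ lies on a compact connected submanifold of dimension $k$. Hence there is a component $\mathcal C$ whose general member is irreducible and whose members cover a set of positive measure in $\cX_\sigma$.

All members of $\mathcal C$ are connected, so each lies over a single $t$. They have the same homology class, and their volume is its pairing with $[\omega_t]^k/k!$. Those which meet a given compact set thus have bounded volume, and hence bounded diameter by Lelong's inequality. By Bishop's compactness theorem, the projection from the universal cycle over $\mathcal C$ to $\cX_\sigma$ is proper. Its image is analytic and has positive measure, so it is all of $\cX_\sigma$.

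Now let $t_j\to0$. Choose $x\in\cX_\sigma$ over a very general point of $X_0$, and points $x_j\to x$ over very general points of $X_{t_j}$. Let $F$ and $F_j$ be the lifts through $x$ and $x_j$ of the fibres of the $\sigma$-reductions. By Theorem \ref{reduction}, a member of $\mathcal C$ through $x_j$ has support $F_j$. A subsequence of these members converges to a member through $x$, whose support is $F$ for the same reason. Along this subsequence, $F_j$ eventually lies in a tubular neighbourhood of $F$ in $\cX_\sigma$. The retraction $F_j\to F$ is compatible with the maps to $\Pi$, up to conjugation. It has nonzero degree, since $F_j$ is not homologous to zero.

Thus $a(F_j)=a(F)$ by \eqref{degree}, which also shows that lifting a fibre does not change $a$. Proposition \ref{formula} and part (i) give $\gd(X_{t_j})=\gd(X_0)$ for all large $j$ in the subsequence. Since the sequence $t_j$ was arbitrary, $\gd(X_t)$ is constant near $0$.
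\end{proof}

Our proof uses the family in an essential way, and it leaves open the following question (compare \cite{Den25}).

\begin{quest}
Do homeomorphic compact K\"ahler manifolds with linear fundamental group have the same $\Gamma$-dimension?
\end{quest}

\subsection{Euler characteristic and $L^2$-Betti numbers}

\begin{proof}[Proof of Theorem \ref{C}]
Apply Theorem \ref{A} with $d=n$. On $X'_\tau$ we have $h^{p,0}_{(2)}=0$ for $p<n$ and $h^{n,0}_{(2)}>0$. By \eqref{atiyah} we get $\chi(X',K_{X'})>0$, and so $\chi(X,K_X)>0$. On $X^u$ we also have $h^{p,0}_{(2)}=0$ for $p<n$. There \eqref{atiyah} gives $h^{n,0}_{(2)}=\chi(X,K_X)>0$.
\end{proof}

For aspherical manifolds we obtain a converse to the vanishing theorem of Cheeger and Gromov.

\begin{cor}
Let $X$ be an aspherical compact K\"ahler manifold of positive dimension whose fundamental group is linear over some field. The following are equivalent:
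\begin{itemize}
\item[(i)] $\pi_1(X)$ has no nontrivial abelian normal subgroup;
\item[(ii)] $\chi(X,K_X)>0$;
\item[(iii)] some $L^2$-Betti number of $X^u$ is nonzero.
\end{itemize}
\end{cor}

\begin{proof}
Assume (i). Then $\pi_1(X)$ has no nontrivial solvable normal subgroup, so it embeds in the quotient of its Zariski closure by the radical. The contractible K\"ahler manifold $X^u$ has no compact subvariety of positive dimension. Hence this embedding is generically large, and Theorem \ref{C} gives (ii). Formula \eqref{atiyah} shows that (ii) implies (iii). Finally, $\pi_1(X)$ is torsion-free, and a group with an infinite amenable normal subgroup has vanishing $L^2$-Betti numbers \cite{CG86}. So (iii) implies (i).
\end{proof}

\end{document}
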